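\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bM}{\mathbf M}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sE}{\mathsf E}
\newcommand{\dv}{\operatorname{div}}

\title[From Vlasov-Boltzmann to Stokes-Cahn-Hilliard]{Global Hilbert expansion for a critical Vlasov-Boltzmann mixture and the Stokes-Cahn-Hilliard limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q20; 76P05; 82C26}
\keywords{Hilbert expansion; Vlasov-Boltzmann mixture; Cahn-Hilliard equation; Model H; $L^2-L^\infty$ framework}

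\begin{document}

\begin{abstract}
We study the Vlasov-Boltzmann system for two species of hard spheres that repel each other, in a periodic box of side $1/\e$ and near the critical point of demixing. We prove that its evolution on the time scale $\e^{-4}$ is governed by the Cahn-Hilliard equation coupled to a Stokes flow with capillary force. This is Model H of Hohenberg and Halperin without inertia, with a quench depth fixed by the conservation of mass and energy. The smooth limiting solution may be arbitrarily large, and the Hilbert expansion around it is justified to any order for macroscopic times up to $c|\ln\e|$. The proof follows the $L^2-L^\infty$ scheme of Guo and Xiao. Its new ingredient is an $L^2$ estimate that remains uniform although the free energy is degenerate and not convex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Vlasov-Boltzmann system for a binary mixture}
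The Vlasov-Boltzmann system of \cite{BL,BELM1} is a basic kinetic model for a fluid that separates into two phases. It conserves mass, momentum and energy, satisfies an $H$ theorem, and has a phase transition. In continuum mechanics the same phenomenon is described by Model H \cite{HH}, in which the Cahn-Hilliard equation \cite{CH} is coupled to a viscous incompressible flow. This model is usually obtained from thermodynamic postulates or by formal expansions. To our knowledge, it has remained open whether it, or even the Cahn-Hilliard equation alone, follows rigorously from a kinetic equation with conservative collisions.

We give such a derivation near the critical point, where the inertia of the fluid turns out to be negligible. For $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$, the distributions $F=(F_+,F_-)$ of the two species satisfy
\begin{equation}\label{vb}
\begin{split}
&\e^3\partial_tF_\pm+v\cdot\nabla_xF_\pm+E_\pm\cdot\nabla_vF_\pm=\frac1\e Q(F_\pm,F_++F_-),\\
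&E_\pm=-\nabla_xU_\e*\int_{\R^3}F_\mp\,dv .
\end{split}
\end{equation}
Here $U_\e*f(x)=\int_{\R^3}U(y)f(x-\e y)\,dy$, and $U\in C_c^\infty(\R^3)$ is radial and nonnegative with $\int U=1$. The hard sphere collision operator is
$$Q(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,[F(v')G(v_*')-F(v)G(v_*)]\,d\omega dv_*,$$
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. In the microscopic variables
\begin{equation}\label{micro}
\tau=t/\e^4,\qquad y=x/\e,
\end{equation}
the parameter $\e$ disappears from \eqref{vb}. Thus we study one fixed gas in a box of side $1/\e$. Its conserved energy is
$$\mathcal H(F)=\iint\frac{|v|^2}2(F_++F_-)\,dvdx+\int\Big(\int F_+dv\Big)U_\e*\Big(\int F_-dv\Big)dx .$$
If both species have density one and temperature $T$, a small concentration wave with wave vector $\xi$ costs a free energy proportional to $T-\widehat U(\e\xi)$. Since $\max\widehat U=\widehat U(0)=1$, the critical state is
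$$\bM=(M,M),\qquad M=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad\mathcal H(\bM)=4.$$
We consider states whose energy is $4+3\theta_*\e^2$ to leading order, with $\theta_*\in\R$ arbitrary.

Write $\overline f=\int_{\T^3}f\,dx$ and $f^\circ=f-\overline f$. At the hydrodynamic level, the mixture obeys the Stokes-Cahn-Hilliard system
\begin{equation}\label{H}
\begin{cases}
\partial_t\phi+u\cdot\nabla\phi=D\Delta\mu,\\[2pt]
\mu=-\kappa\Delta\phi+\frac1{12}\phi^3+\big(\theta_*+\frac7{12}\overline{\phi^2}\big)\phi,\\[2pt]
-\eta\Delta u+\nabla p=-\phi\nabla\mu,\qquad\dv u=0,\qquad\overline u=0,
\end{cases}
\end{equation}
where the positive constants $\kappa,D,\eta$ are given in \eqref{coef}. For every smooth datum, \eqref{H} has a global smooth solution (Proposition \ref{limitsys}). Our goal is to construct solutions of \eqref{vb} such that
\begin{equation}\label{limit}
\frac1{2\e}\int(F_+-F_-)\,dv-\phi\to0,\qquad\frac1{2\e^3}\int v(F_++F_-)\,dv-u\to0
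\end{equation}
as $\e\to0$, uniformly for $x\in\T^3$ and $0\le t\le c_0|\ln\e|$.

The strategy is the one used by Guo and Xiao \cite{GX} for the relativistic Vlasov-Maxwell-Boltzmann system. One expands to high order around a global solution of the limit system. The remainder is estimated in $L^2$, where its coupling to the field is cancelled by the field energy. It is then estimated in $L^\infty$ along curved characteristics, with a loss of powers of $\e$ that the order of the expansion pays for. In our problem the field energy has the unfavorable sign, and at the critical point it cancels the entropy to leading order. Most of the work goes into this difficulty.

\subsection{Hilbert expansion}\label{HE}
For pairs of functions put
$$\cQ(F,G)_\pm=Q(F_\pm,G_++G_-),\qquad\cB(F,G)=\cQ(F,G)+\cQ(G,F),\qquad\bL=-\cB(\bM,\cdot).$$
Let $\langle f,h\rangle=\int fh\,dv$, summed over the species in the case of pairs, and
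$$q=\frac{|v|^2-3}2,\qquad A=v\otimes v-\frac{|v|^2}3I,\qquad B=\frac{|v|^2-5}2v.$$
Let $\bP$ be the orthogonal projection of $L^2(Mdv)^2$ onto the collision invariants,
$$(\bP g)_\pm=a_\pm+b\cdot v+cq,\qquad g^\perp=g-\bP g.$$
A pair $H$ is called microscopic if $\bP(H/M)=0$. The collision frequency $\nu$ of $\bL$ satisfies $\nu\approx1+|v|$. We use the following fact from \cite{G03}: the form $\langle\bL(Mg),f\rangle$ is symmetric, it vanishes when $g=\bP g$, and for some $\delta_0>0$,
\begin{equation}\label{gap}
\langle\bL(Mg),g\rangle\ge\delta_0\int\nu M|g^\perp|^2dv .
\end{equation}
If $H_\pm=H_s\pm H_d$, then $(\bL H)_\pm=2LH_s\pm2L_dH_d$, where $Lf=-Q(M,f)-Q(f,M)$ and $L_df=-Q(f,M)$. Define
\begin{equation}\label{coef}
\begin{gathered}
\kappa=\frac16\int|y|^2U\,dy,\qquad D=\frac16\int v\cdot L_d^{-1}(vM)\,dv,\\
\eta=\frac1{20}\int A:L^{-1}(AM)\,dv,\qquad\lambda=\frac16\int B\cdot L^{-1}(BM)\,dv.
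\end{gathered}
\end{equation}

We look for a formal solution of the form
\begin{equation}\label{ansatz}
F_\pm=\rho_\pm\mathcal M+\e^4H_\pm,\qquad\rho_\pm=1\pm\e\phi+\e^2r .
\end{equation}
Here $H$ is microscopic, and $\mathcal M$ is the Maxwellian with density one, velocity $\e^3u$ and temperature
$$T=\overline T+\e^3\vartheta,\qquad\overline T=1+\e^2\theta(t).$$
The unknown is the formal series
$$Z=(\phi,r,u,\theta,\vartheta,\mu,p,H)=\sum_{n\ge0}\e^nZ_n,\qquad\overline r=\overline\vartheta=\overline p=0 .$$
With the chemical potentials $m_\pm=\overline T\ln\rho_\pm+U_\e*\rho_\mp$, we impose
\begin{equation}\label{con}
\begin{gathered}
\tfrac12(m_+-m_-)=\e^3\mu,\qquad\tfrac12(m_++m_-)^\circ=-\e^3\vartheta+\e^4p,\\
\mathcal H(F)=4+3\theta_*\e^2,\qquad\overline{(1+\e^2r)u}=0 .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{gradm}
\overline T\,\nabla\ln\rho_\pm-E_\pm=\nabla m_\pm=\nabla(\pm\e^3\mu-\e^3\vartheta+\e^4p).
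\end{equation}

In the rest of this subsection, $O(\e^l)$ stands for $\e^l$ times a power series in $\e$ whose coefficients are polynomial expressions in $Z$, its derivatives and its integrals. We have $U_\e*f=f+\kappa\e^2\Delta f+O(\e^4)$ and
\begin{align*}
\tfrac12\ln(\rho_+/\rho_-)&=\e\phi+\e^3(\tfrac13\phi^3-r\phi)+O(\e^5),\\
\tfrac12\ln(\rho_+\rho_-)&=\e^2(r-\tfrac12\phi^2)+O(\e^4),\\
\mathcal H(F)&=4+\e^2(3\theta-\overline{\phi^2})+O(\e^4).
\end{align*}
So \eqref{con} is equivalent to
\begin{equation}\label{S1}
\begin{gathered}
\mu=-\kappa\Delta\phi+\tfrac13\phi^3+(\theta-r)\phi+O(\e),\qquad r=\tfrac14(\phi^2)^\circ+O(\e),\\
\theta=\theta_*+\tfrac13\overline{\phi^2}+O(\e),\qquad\overline u=O(\e).
\end{gathered}
\end{equation}

Let $\cN(F)$ be the left side of \eqref{vb} minus the right side. Since $E_\pm=O(\e)$ and $\partial_tF=O(\e)$, substituting \eqref{gradm} gives
$$\cN(F)_\pm=\e^3\big[(\bL H)_\pm+(\pm v\cdot\nabla\mu+v\otimes v:\nabla u+B\cdot\nabla\vartheta)M\big]+O(\e^4).$$
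The microscopic part of the equation $\cN(F)=0$ is therefore
\begin{equation}\label{S2}
H_\pm=\mp\tfrac12L_d^{-1}(vM)\cdot\nabla\mu-\tfrac12L^{-1}(AM):\nabla u-\tfrac12L^{-1}(BM)\cdot\nabla\vartheta+O(\e).
\end{equation}
Put $\sigma(u)=\nabla u+\nabla u^T-\frac23(\dv u)I$. By rotational symmetry and parity, up to $O(\e)$,
$$\langle v,H_d\rangle=-D\nabla\mu,\qquad\langle A,H_s\rangle=-\eta\sigma(u),\qquad\langle B,H_s\rangle=-\lambda\nabla\vartheta.$$

We turn to the moments of $\cN(F)=0$, writing $\rho=\rho_++\rho_-$. The two mass balances are exactly
$$\partial_t\phi+\dv(\phi u+\langle v,H_d\rangle)=0,\qquad\e^2\partial_tr+\dv((1+\e^2r)u)=0.$$
The momentum balance is
$$\nabla(\rho T)-\sum_\pm\rho_\pm E_\pm+2\e^4\dv\langle A,H_s\rangle=O(\e^6).$$
By \eqref{gradm}, its first two terms add up to $2\e^4\phi\nabla\mu+\e^4\rho\nabla p+\e^3\vartheta\nabla\rho$, and $\nabla\rho=O(\e^2)$. From the balance of kinetic energy we subtract $\frac52\overline T$ times the balance of total mass. Since $\partial_t\rho$, $\partial_tT$ and $\sum\rho_\pm E_\pm$ are $O(\e^2)$, the result is $2\e^4\dv\langle B,H_s\rangle=O(\e^5)$. Keeping only the mean-free parts of the last two balances, we obtain
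\begin{equation}\label{S3}
\begin{gathered}
\partial_t\phi+\dv(\phi u)=D\Delta\mu+O(\e),\qquad\dv u=O(\e),\\
-\eta\dv\sigma(u)+\nabla p+(\phi\nabla\mu)^\circ=O(\e),\qquad\lambda\Delta\vartheta=O(\e).
\end{gathered}
\end{equation}
The right sides of the last three equations have mean zero. The two mean values that we discarded vanish automatically. This follows from \eqref{con}, the mass balances and the identities
\begin{gather*}
\sum_\pm\int\langle v,\cN(F)_\pm\rangle dx=\e^3\frac d{dt}\sum_\pm\iint vF_\pm,\\
\sum_\pm\int\Big\langle\frac{|v|^2}2+U_\e*\rho_\mp,\cN(F)_\pm\Big\rangle dx=\e^3\frac d{dt}\mathcal H(F).
\end{gather*}
Hence \eqref{S1}, \eqref{S2} and \eqref{S3} are together equivalent to \eqref{con} and $\cN(F)=0$.

At order $\e^0$ we find $\vartheta_0=0$, and eliminating $r_0$ and $\theta_0$ gives \eqref{H}. The higher coefficients are constructed in Proposition \ref{coeff}. Given an integer $k$, we define $F^a$ by inserting
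$$Z^a=\sum_{n=0}^{k+2}\e^nZ_n$$
into \eqref{ansatz}, and we write $F=F^a+R$.

\subsection{Notations}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $\e$ and $t$, and $X\approx Y$ if also $Y\lesssim X$. For distribution functions,
$$\|R\|_2^2=\iint\frac{|R|^2}M\,dvdx,\qquad\|R\|_*=\sup_{x,v}\frac{|R|}{M^{2/3}},$$
so that $\|R\|_2\lesssim\|R\|_*$. For relative fluctuations $g$, the symbols $|g|_0$ and $|g|_\nu$ denote the norms of $L^2(Mdv)$ and $L^2(\nu Mdv)$. Their $L^2_x$ norms are $\|g\|$ and $\|g\|_\nu$. For functions of $x$ alone, $\|\cdot\|$ is the $L^2(\T^3)$ norm.

\subsection{Main results}
\begin{theorem}\label{main}
Let $\theta_*\in\R$, $\phi^{\rm in}\in C^\infty(\T^3)$ and $k\ge9$. Let $(\phi_0,u_0)$ be the global solution of \eqref{H} with datum $\phi^{\rm in}$, and let $F^a$ be the corresponding expansion. There are $c_0,\e_0,C>0$ with the following property. For $0<\e\le\e_0$ there exist data satisfying
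\begin{equation}\label{data}
F^{\rm in}\ge0,\qquad\|F^{\rm in}-F^a(0)\|_*\le\e^k,\qquad\|\nabla_{x,v}F^{\rm in}\|_*<\infty .
\end{equation}
For all such data, \eqref{vb} has a nonnegative solution on $0\le t\le c_0|\ln\e|$, unique in the class of Lemma \ref{local}. On this interval,
\begin{equation}\label{est1}
\|F(t)-F^a(t)\|_*\le C\e^{k-\frac72}e^{Ct},\qquad e^{Ct}\le\e^{-\frac12},
\end{equation}
and
\begin{equation}\label{est2}
\Big\|\frac1{2\e}\int(F_+-F_-)dv-\phi_0\Big\|_{L^\infty}+\Big\|\frac1{2\e^3}\int v(F_++F_-)dv-u_0\Big\|_{L^\infty}\le C\e^2e^{Ct}.
\end{equation}
In particular, \eqref{limit} holds.
\end{theorem}

\begin{remark}
No smallness or stability is required of $\phi^{\rm in}$. The theorem covers the range $\theta_*<-4\pi^2\kappa$, in which the mixed state $\phi=0$ is linearly unstable and spinodal decomposition takes place. The kinetic data are well prepared, as in \cite{GJ,GX}, and we do not treat initial layers.
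\end{remark}

\begin{remark}
System \eqref{H} differs in two respects from the isothermal Navier-Stokes-Cahn-Hilliard system. First, there is no inertia, because momentum relaxes in the microscopic time $\e^{-2}$ while the concentration needs the time $\e^{-4}$. Second, the coefficient of $\phi$ in $\mu$ contains the spatial constant $\frac7{12}\overline{\phi^2}$, because the box is isolated. A part $\frac13\overline{\phi^2}$ comes from the heat released by demixing, and a part $\frac14\overline{\phi^2}$ from the conservation of mass.
\end{remark}

We now describe the proof. Section \ref{sL2} contains the $L^2$ estimate. Let $d$ be the concentration carried by $R$. The second variation of the free energy is, as far as $d$ is concerned, only of size
$$\int d\,(d-U_\e*d)\,dx+O(\e^2)\|d\|^2,$$
and the second term has no sign. So an error of size $\|d\|^2$, harmless in \cite{GJ,GX}, would here produce the growth $e^{Ct/\e^2}$. We avoid such errors in three ways.
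\begin{enumerate}
\item The weight in the entropy includes the variations of density and mean temperature. The term that transport and force produce from this weight is then odd in $v$, and cannot couple $d$ to itself.
\item We restore positivity by adding $K\e^2\|U_\e*d\|^2$ to the free energy. The time derivative of this term involves only the diffusion flux and the fluid velocity.
\item All remaining couplings of $d$ are absorbed by the collisional, viscous and thermal dissipations. We extract the last two by the moment method of \cite{G03}, with elliptic test functions as in \cite{EGKM}.
\end{enumerate}
Section \ref{sLinf} passes from $L^2$ to $L^\infty$ by the double Duhamel argument of \cite{G10}, along curved characteristics as in \cite{EGM,GJ,GX}. Since the force is a smooth convolution, it needs no representation formula. The theorem is proved in Section \ref{sproof}. The Appendix treats the collision kernels, the limit system and the coefficients $Z_n$.

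Finally, we recall earlier work. Bastea and Lebowitz \cite{BL} introduced the model and simulated spinodal decomposition in it. The closest results are those of Bastea, Esposito, Lebowitz and Marra. In \cite{BELM1} they obtained Vlasov-Euler and incompressible Vlasov-Navier-Stokes limits, in which the potential keeps a macroscopic range. In \cite{BELM2} they derived a sharp interface model by formal expansions. The equilibria were studied in \cite{CCELM}. Esposito, Guo and Marra \cite{EGM} proved, in one space dimension, the stability of the free energy minimizers and the instability of the mixed state at low temperature.

Nonlocal Cahn-Hilliard equations have been obtained from lattice gases \cite{GL} and from kinetic equations whose collisions do not conserve momentum \cite{MM,EMPS}. No fluid velocity survives in those limits. Formal kinetic derivations of local Cahn-Hilliard models are given in \cite{TN,Gi}, and we refer to \cite{Ab} for the analysis of Model H. The justification of Hilbert expansions goes back to Caflisch \cite{Ca}. Recent results with self-consistent fields \cite{LWW,WXZ,YZW} concern Euler-Poisson limits, in which there is no phase transition.

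\section{$L^2$ estimate for $R$}\label{sL2}

In this section and the next, $F$ is a solution in the class of Lemma \ref{local} on an interval $[0,t_0]$ with $t_0\le c_0|\ln\e|$. We assume that $\e$ is small and that
\begin{equation}\label{boot}
\sup_{0\le t\le t_0}\|R(t)\|_*\le\e^4 .
\end{equation}
The letters $\rho_\pm,\phi,r,\theta,\overline T,\mathcal M,H$ now refer to $Z^a$, and $E^a$ is the field of $F^a$. We freely use the bounds of Proposition \ref{coeff}(ii). Put
$$n_\pm=\langle1,R_\pm\rangle=s\pm d,\qquad j_\pm=\langle v,R_\pm\rangle,\qquad j=j_++j_-,\qquad E^R_\pm=-\nabla U_\e*n_\mp .$$
With $E=E^a+E^R$ and $\cN=\cN(F^a)$, the remainder solves
\begin{equation}\label{rem}
\e^3\partial_tR_\pm+v\cdot\nabla_xR_\pm+E_\pm\cdot\nabla_vR_\pm+E^R_\pm\cdot\nabla_vF^a_\pm=\frac1\e\mathcal C_\pm-\cN_\pm,
\end{equation}
where
$$\mathcal C=\cQ(F,F)-\cQ(F^a,F^a)=\cB(F^a+\tfrac12R,R).$$
In particular,
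\begin{equation}\label{cont}
\e^3\partial_tn_\pm+\dv j_\pm=-\langle1,\cN_\pm\rangle .
\end{equation}
Since $|\nabla^lE^R|\lesssim\e^{-1-l}\|R\|_*$, assumption \eqref{boot} and Proposition \ref{coeff}(ii) give
\begin{equation}\label{Ebd}
|E|+|\nabla E|\lesssim\e,\qquad|\nabla\ln\rho_\pm-E_\pm|\lesssim\e^3 .
\end{equation}

\begin{proposition}\label{L2}
There is a Lipschitz function $\cE(t)$ with $\e^2\|R\|_2^2\lesssim\cE\lesssim\|R\|_2^2$ and
$$\frac{d\cE}{dt}\lesssim\cE+\e^{-2}|\overline j|^2+\e^{-8}\|\cN\|_2^2 .$$
\end{proposition}

The proof is given at the end of the section.

\subsection{The modified free energy}
Let $M_{\overline T}$ be the centered Maxwellian with density one and temperature $\overline T$. It cannot serve as a weight, because $\partial_t\ln M_{\overline T}$ grows like $|v|^2$. We use instead
$$M_\e=M\Big(1+\frac{\e^2\theta q}{1+\e|v|^2}\Big),\qquad G_\pm=\rho_\pm M_\e,\qquad R_\pm=G_\pm g_\pm .$$
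The function $M_\e$ is even in $v$. Since $M_{\overline T}=M(1+\e^2\theta q)+O(\e^4M^{2/3})$,
\begin{equation}\label{wt}
\Big|\frac{G_\pm}M-1\Big|\lesssim\e,\qquad\Big|\frac{M_\e}M-1\Big|\lesssim\e^2\nu^2,\qquad\|M_\e-M_{\overline T}\|_*\lesssim\e^3 .
\end{equation}
Thus $\|g\|\approx\|R\|_2$. Let $a=(a_+,a_-)$, $b$, $c$ be the coefficients of $\bP g$, and set
\begin{align*}
\sE&=\|s\|^2+\int d\,(d-U_\e*d)\,dx+\e^2\|d\|^2+\|g-a\|^2,\\
\cD&=\e^{-4}\|g^\perp\|_\nu^2+\e^{-2}\big(\|b\|^2+\|c^\circ\|^2\big),\\
\cE_1&=\sum_\pm\iint G_\pm g_\pm^2+\frac2{\overline T}\int n_+U_\e*n_-\,dx+K\e^2\|U_\e*d\|^2 .
\end{align*}
Note that $\|g-a\|\approx\|b\|+\|c\|+\|g^\perp\|$.

\begin{lemma}\label{coer}
We have
\begin{equation}\label{ctrl}
\e\|g\|+\e\|\nabla U_\e*n_\pm\|+\|a_++a_-\|+\|\rho_+g_++\rho_-g_-\|\lesssim\sqrt\sE\lesssim\|g\| .
\end{equation}
If $K$ is a large enough constant, then $\cE_1\approx\sE$.
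\end{lemma}

\begin{proof}
The function $\widehat U$ is real and rapidly decreasing. Moreover $|\widehat U(\xi)|<1$ for $\xi\ne0$, and $\widehat U=1-\kappa|\xi|^2+O(|\xi|^4)$. Therefore
\begin{equation}\label{symb}
1+\widehat U\approx1,\qquad|\xi|^2\widehat U^2\lesssim1-\widehat U,\qquad1\lesssim\widehat U^2+(1-\widehat U).
\end{equation}
The second bound gives $\e\|\nabla U_\e*n_\pm\|\lesssim\sqrt\sE$. By \eqref{wt}, $n_\pm=\rho_\pm a_\pm+O(\e^2|g|_0)$. The other bounds in \eqref{ctrl} follow from this and from $\|s\|+\e\|n_\pm\|\lesssim\sqrt\sE$.

Next, splitting $g_\pm$ into its average with respect to $G_\pm dv$ and the rest, we have
$$\int G_\pm g_\pm^2\,dv=\frac{n_\pm^2}{\int G_\pm dv}+\min_{\alpha\in\R}\int G_\pm(g_\pm-\alpha)^2dv .$$
The minimum is comparable to $|g_\pm-a_\pm|_0^2$, since $G_\pm\approx M$. Also $(\int G_\pm dv)^{-1}=1\mp\e\phi+O(\e^2)$ and $\overline T=1+O(\e^2)$. Hence
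\begin{align*}
&\sum_\pm\int\frac{n_\pm^2\,dx}{\int G_\pm dv}+\frac2{\overline T}\int n_+U_\e*n_-\,dx\\
&\quad=2\int s(s+U_\e*s)\,dx+2\int d\,(d-U_\e*d)\,dx+O\big(\e\|s\|\|d\|+\e^2\|s\|^2+\e^2\|d\|^2\big).
\end{align*}
By \eqref{symb}, the first term is comparable to $\|s\|^2$. The error is at most half of that term plus $C\e^2\|d\|^2$. The last bound in \eqref{symb} shows that for large $K$ and small $\e$, the terms $K\e^2\|U_\e*d\|^2$ and $\int d(d-U_\e*d)dx$ together dominate $(C+1)\e^2\|d\|^2$.
\end{proof}

We fix such a $K$.

\begin{lemma}\label{coll}
For every pair $f(v)$, pointwise in $(t,x)$,
$$|\langle\mathcal C+\bL(Mg^\perp),f\rangle|\lesssim\big(\e|g^\perp|_\nu+\e^3|\bP g|_0\big)|f|_\nu .$$
\end{lemma}

\begin{proof}
The weak form of $Q$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{tri}
|\langle Q(Mf_1,Mf_2),f_3\rangle|\lesssim|f_1|_\nu|f_2|_\nu|f_3|_\nu .
\end{equation}
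Let $F^m=F^a+R/2$ and $F^e=(\rho_+M_{\overline T},\rho_-M_{\overline T})$. By \eqref{boot} and \eqref{wt},
$$\|F^m-F^e\|_*+\|G-F^e\|_*\lesssim\e^3,\qquad\|F^m-\bM\|_*\lesssim\e .$$
Products of pairs are taken componentwise. Since $\bP g$ is a collision invariant, $\cB(F^e,F^e\bP g)=0$. Consequently
\begin{align*}
\mathcal C+\bL(Mg^\perp)={}&\cB(F^m-F^e,G\bP g)+\cB(F^e,(G-F^e)\bP g)\\
&+\cB(F^m-\bM,Gg^\perp)+\cB(\bM,(G-\bM)g^\perp).
\end{align*}
We apply \eqref{tri} to each term. For the last one we use the first bound in \eqref{wt}.
\end{proof}

\begin{lemma}\label{energy}
We have
$$\frac{d\cE_1}{dt}+\delta_0\e^{-4}\|g^\perp\|_\nu^2\lesssim\sE+\sqrt{\sE\cD}+\e^3\cD+\e^{-8}\|\cN\|_2^2 .$$
\end{lemma}

\begin{proof}
Multiplying \eqref{rem} by $\e^{-3}g_\pm$ gives
$$\frac12\frac d{dt}\sum_\pm\iint G_\pm g_\pm^2=I_1+I_2+I_3+I_4-\e^{-3}\int\langle\cN,g\rangle dx,$$
where
\begin{align*}
I_1&=-\frac12\sum_\pm\iint g_\pm^2\partial_tG_\pm,&
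I_2&=-\frac1{2\e^3}\sum_\pm\iint g_\pm^2(v\cdot\nabla_x+E_\pm\cdot\nabla_v)G_\pm,\\
I_3&=\frac1{\e^4}\int\langle\mathcal C,g\rangle dx,&
I_4&=-\frac1{\e^3}\sum_\pm\iint g_\pm E^R_\pm\cdot\nabla_vF^a_\pm .
\end{align*}
By \eqref{ctrl}, the term containing $\cN$ is $O(\e^{-4}\|\cN\|_2\sqrt\sE)$. The same bound holds for the contributions of $\cN$ through \eqref{cont} below, and we do not display them.

\emph{The term $I_1$.} We have $|\partial_tG_\pm|\lesssim\e M$ and $\int\partial_tG_\pm dv=\pm\e\partial_t\phi+O(\e^2)$. Writing $g=a+(g-a)$ and using \eqref{ctrl},
$$|I_1|\lesssim\e\|g\|\|g-a\|+\e\|a_++a_-\|\|a_+-a_-\|+\e^2\|a\|^2\lesssim\sE .$$

\emph{The term $I_2$.} We compute
$$(v\cdot\nabla_x+E_\pm\cdot\nabla_v)G_\pm=G_\pm v\cdot(\nabla\ln\rho_\pm-E_\pm)+\e^2\theta\rho_\pm ME_\pm\cdot\nabla_v\frac q{1+\e|v|^2}.$$
This function is odd in $v$, and it is $O(\e^3\nu M)$ by \eqref{Ebd}. So only the product of the even and odd parts of $g_\pm$ contributes to $I_2$. The odd part is $b\cdot v$ plus the odd part of $g_\pm^\perp$. Hence
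$$|I_2|\lesssim\big(\e^{-1}\sqrt\sE+\|g^\perp\|_\nu\big)\big(\|b\|+\|g^\perp\|_\nu\big)\lesssim\sqrt{\sE\cD}+\e^3\cD .$$

\emph{The term $I_3$.} The conservation laws give $\langle\mathcal C,\bP g\rangle=0$. By \eqref{gap} and Lemma \ref{coll},
$$I_3\le-(\delta_0-C\e)\e^{-4}\|g^\perp\|_\nu^2+C\e^{-1}\|\bP g\|\|g^\perp\|_\nu\le-\frac{\delta_0}{2\e^4}\|g^\perp\|_\nu^2+C\sqrt{\sE\cD}.$$

\emph{The term $I_4$.} Define $X_\pm=\e^{-3}(\nabla_vF^a_\pm+vG_\pm/\overline T)$. Then
$$I_4=\frac1{\e^3\overline T}\sum_\pm\int E^R_\pm\cdot j_\pm\,dx-\sum_\pm\iint g_\pm E^R_\pm\cdot X_\pm .$$
By \eqref{cont}, the first sum is cancelled by the derivative of the field energy $\overline T^{-1}\int n_+U_\e*n_-\,dx$. The derivative of the factor $\overline T^{-1}$ leaves $O(\e^2\|n_+\|\|n_-\|)=O(\sE)$.

For the second sum, we write
$$X_\pm=\rho_\pm X+\e\nabla_vH_\pm,\qquad X=\e^{-3}(\nabla_v\mathcal M+vM_\e/\overline T).$$
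Since $\nabla_vM_{\overline T}=-vM_{\overline T}/\overline T$, we get $\|X\|_*+\|\nabla_xX\|_*\lesssim1$ from \eqref{wt}. Also $\int X_\pm dv=0$, because $M_\e$ is even. So $a_\pm$ does not contribute. The contributions of $b$, $c^\circ$ and $g^\perp$ are bounded by
$$C\|E^R\|\big(\|b\|+\|c^\circ\|+\|g^\perp\|\big)\lesssim\sqrt{\sE\cD}.$$
It remains to treat $\overline c$. The functions $\psi_\pm=\dv\langle q,X_\pm\rangle$ are bounded, and $\psi_+-\psi_-=O(\e)$. Integrating by parts, the contribution of $\overline c$ has absolute value
$$\Big|\overline c\sum_\pm\int\psi_\pm\,U_\e*n_\mp\,dx\Big|\lesssim|\overline c|\big(\|s\|+\e\|d\|\big)\lesssim\sE .$$

\emph{The added term.} By parity, $j_\pm=\rho_\pm b\int v_1^2M_\e dv+O(|g^\perp|_0)$. Thus
$$\|j_+-j_-\|\lesssim\e\|b\|+\|g^\perp\|\lesssim\e^2\sqrt\cD .$$
By \eqref{cont} and \eqref{ctrl}, the derivative of $\e^2\|U_\e*d\|^2$ is
$$\e^{-1}\int(\nabla U_\e*U_\e*d)\cdot(j_+-j_-)\,dx=O(\sqrt{\sE\cD}).$$
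Adding these estimates proves the lemma.
\end{proof}

\subsection{Viscous and thermal dissipation}
\begin{lemma}\label{macro}
There are $\delta_1>0$ and a Lipschitz function $\mathcal I(t)$ with $|\mathcal I|\lesssim\sE$ such that
$$\e\frac{d\mathcal I}{dt}+\delta_1\e^{-2}\big(\|b\|^2+\|c^\circ\|^2\big)\lesssim\e^{-4}\|g^\perp\|_\nu^2+\sE+\e^{-2}\big(|\overline j|^2+\|\cN\|_2^2\big).$$
\end{lemma}

\begin{proof}
Let $\widetilde R=R_++R_-=M_\e(\rho_+g_++\rho_-g_-)$ and $e=\langle q,\widetilde R\rangle$. Put $\gamma=\|g^\perp\|+\e^2\sqrt\sE$. In this proof $O(\cdot)$ refers to the norm of $L^2(\T^3)$. By \eqref{wt} and \eqref{ctrl}, we have $\|\widetilde R\|_2\lesssim\sqrt\sE$ and
$$\widetilde R=M(\rho_+a_++\rho_-a_-+2b\cdot v+2cq)+R^\flat,\qquad\|R^\flat\|_2\lesssim\gamma .$$
Computing Gaussian moments, we find
\begin{equation}\label{mom}
j=2b+O(\gamma),\qquad e=3c+O(\gamma),\qquad\langle A,\widetilde R\rangle=O(\gamma),\qquad\langle B,\widetilde R\rangle=O(\gamma),
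\end{equation}
and
$$\langle A,v\cdot\nabla_x\widetilde R\rangle=\sigma(j)+\dv O(\gamma),\qquad\langle B,v\cdot\nabla_x\widetilde R\rangle=\tfrac53\nabla e+\dv O(\gamma).$$

Let $\psi$ be a component of $A$ or $B$. We test \eqref{rem} with $\psi$ and sum over the species. Since $\int M\nabla_v\psi\,dv=0$,
$$\|\langle\nabla_v\psi,R_\pm\rangle\|\lesssim\|g-a\|+\e^2\|a\|\lesssim\sqrt\sE,\qquad|\langle\nabla_v\psi,F^a_\pm\rangle|\lesssim\e^2 .$$
By \eqref{Ebd} and \eqref{ctrl}, both force terms are therefore $O(\e\sqrt\sE)$. By Lemma \ref{coll} and \eqref{tri}, the collision term is $O(\e^{-1}\|g^\perp\|_\nu+\e\sqrt\sE)$. With $\Gamma=\e^{-1}\|g^\perp\|_\nu+\e\sqrt\sE+\|\cN\|_2$, we obtain
\begin{equation}\label{AB}
\begin{split}
\e^3\partial_t\langle A,\widetilde R\rangle+\sigma(j)&=\dv O(\gamma)+O(\Gamma),\\
\e^3\partial_t\langle B,\widetilde R\rangle+\tfrac53\nabla e&=\dv O(\gamma)+O(\Gamma).
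\end{split}
\end{equation}

Testing \eqref{rem} with $v$ and $q$ gives
\begin{align*}
\e^3\partial_tj+\dv\langle v\otimes v,\widetilde R\rangle&=\sum_\pm(E_\pm n_\pm+E^R_\pm\rho_\pm)+O(\|\cN\|_2),\\
\e^3\partial_te+\dv\langle vq,\widetilde R\rangle&=\sum_\pm\big(E_\pm\cdot j_\pm+E^R_\pm\cdot\langle v,F^a_\pm\rangle\big)+O(\|\cN\|_2).
\end{align*}
Here $\sum E^R_\pm\rho_\pm=-2\nabla U_\e*s+O(\e\|E^R\|)$. The other force terms are $O(\e\|g\|+\e\|E^R\|)$. So by \eqref{ctrl},
\begin{equation}\label{dtje}
\e^3\|\partial_t(j,e)\|_{H^{-1}}\lesssim\sqrt\sE+\|\cN\|_2 .
\end{equation}

Let $z_1=(-\Delta)^{-1}j^\circ$, $z_2=(-\Delta)^{-1}e^\circ$ and
$$\mathcal I=\int\langle A,\widetilde R\rangle:\nabla z_1+\langle B,\widetilde R\rangle\cdot\nabla z_2\,dx .$$
Then $|\mathcal I|\lesssim\sE$ by \eqref{mom}. Moreover,
$$\int\sigma(j):\nabla z_1\,dx=\|j^\circ\|^2+\frac13\int\dv j\,\dv z_1\,dx\ge\|j^\circ\|^2,\qquad\int\nabla e\cdot\nabla z_2\,dx=\|e^\circ\|^2 .$$
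We test \eqref{AB} with $\nabla z_1$ and $\nabla z_2$, whose $H^1$ norms are bounded by $C\|(j^\circ,e^\circ)\|$. Their time derivatives are controlled by \eqref{dtje}. This yields
$$\e^3\frac{d\mathcal I}{dt}+\|(j^\circ,e^\circ)\|^2\lesssim(\gamma+\Gamma)\|(j^\circ,e^\circ)\|+\gamma\big(\sqrt\sE+\|\cN\|_2\big).$$
Since $\gamma\lesssim\e\Gamma$ and $\sqrt\sE\le\e^{-1}\Gamma$, we conclude that
$$\e^3\frac{d\mathcal I}{dt}+\frac12\|(j^\circ,e^\circ)\|^2\lesssim\Gamma^2 .$$
Finally, $\|b\|+\|c^\circ\|\lesssim\|(j^\circ,e^\circ)\|+|\overline j|+\gamma$ by \eqref{mom}. Dividing by $\e^2$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Put $\cE=\cE_1+\delta\e\mathcal I$, with $\delta>0$ small and fixed. Then $\cE\approx\sE$, and the two-sided bound follows from \eqref{ctrl}. By Lemmas \ref{energy} and \ref{macro}, for some $\delta_2>0$,
$$\frac{d\cE}{dt}+\delta_2\cD\lesssim\sE+\sqrt{\sE\cD}+\e^3\cD+\e^{-2}|\overline j|^2+\e^{-8}\|\cN\|_2^2 .$$
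Young's inequality removes $\cD$ from the right side when $\e$ is small.
\end{proof}

\section{Characteristics and $L^\infty$ estimates}\label{sLinf}

We work in the variables \eqref{micro}, in which the force is $\mathsf F_\pm=\e E_\pm$. By \eqref{Ebd},
$$|\mathsf F|\lesssim\e^2,\qquad|\nabla_y\mathsf F|\lesssim\e^3 .$$

\subsection{Characteristics estimates}
For either species, let $(Y,V)(\tau')\in\R^3\times\R^3$ solve
$$\dot Y=V,\qquad\dot V=\mathsf F_\pm(\tau',Y),\qquad(Y,V)(\tau)=(y,v).$$

\begin{lemma}\label{char}
Fix $\delta\in(0,1)$. If $\e$ is small and $\delta\le\tau-\tau'\le1/\delta$, then $|V(\tau')-v|\le1$. Moreover, the map $v\mapsto Y(\tau')$ is injective on $\R^3$, and $|\det\partial_vY(\tau')|\ge\delta^3/2$.
\end{lemma}

\begin{proof}
The first claim follows from $|\mathsf F|\lesssim\e^2$. The matrix $J=\partial_vY$ solves $\ddot J=\nabla_y\mathsf F_\pm J$ with $J(\tau)=0$ and $\dot J(\tau)=I$. By Gr\"onwall's inequality,
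$$J(\tau')=(\tau'-\tau)\big(I+O(\e^3\delta^{-2})\big),$$
uniformly in $v$. This gives the other two claims.
\end{proof}

\subsection{$L^\infty$ estimate of $R$}
\begin{proposition}\label{Linf}
Under \eqref{boot}, for every $t_1\le t_0$,
$$\sup_{t\le t_1}\|R\|_*\lesssim\|R(0)\|_*+\e^{-3/2}\sup_{t\le t_1}\|R\|_2+\e\sup_{t\le t_1}\|\cN\|_* .$$
\end{proposition}

\begin{proof}
Write $\bL=\nu-\mathcal K$ and $h=R/M^{2/3}$. By \eqref{rem},
\begin{equation}\label{heq}
(\partial_\tau+v\cdot\nabla_y+\mathsf F_\pm\cdot\nabla_v)h_\pm+\tilde\nu_\pm h_\pm=M^{-2/3}(\mathcal KR)_\pm+S_\pm,
\end{equation}
where $\tilde\nu_\pm=\nu-\frac23\mathsf F_\pm\cdot v\ge\nu/2$ and
$$M^{2/3}S_\pm=\cB(F^a+\tfrac12R-\bM,R)_\pm-\e E^R_\pm\cdot\nabla_vF^a_\pm-\e\cN_\pm .$$
Conservation of energy in a collision gives
\begin{equation}\label{Qinf}
|Q(F,G)|\lesssim\nu M^{2/3}\|F\|_*\|G\|_*,
\end{equation}
and the same bound holds for the gain and loss terms separately. Also $\e|E^R|\lesssim\e^{-3/2}\|R\|_2$, because $\|\nabla U_\e\|_{L^2}\lesssim\e^{-5/2}$. Let $\Theta=\sup\|R\|_*$ and $\Theta_0=\|R(0)\|_*+\sup|S|/\nu$, with suprema over $t\le t_1$. Then
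\begin{equation}\label{Th0}
\Theta_0\lesssim\|R(0)\|_*+\e\Theta+\e^{-3/2}\sup\|R\|_2+\e\sup\|\cN\|_* .
\end{equation}
Let $\mathsf k=\mathsf k_{2/3}$ be the kernel of Lemma \ref{kernel}. Integrating \eqref{heq} along the characteristics,
\begin{equation}\label{duh}
|h_\pm(\tau,y,v)|\lesssim\Theta_0+\int_0^\tau e^{-\int_{\tau'}^\tau\tilde\nu_\pm}\int\mathsf k(V(\tau')-w)\,|h(\tau',Y(\tau'),w)|\,dwd\tau' .
\end{equation}

Let $m\ge1$. Where $|V(\tau')|\ge m$ we have $\tilde\nu_\pm\gtrsim m$, so these times contribute $O(\Theta/m)$ to \eqref{duh}. The region $|V(\tau')-w|\notin[1/m,m]$ also contributes $O(\Theta/m)$. In the remaining region, $\mathsf k\lesssim m$ and $|w|\le2m$. Fixing $m$ large, we obtain
\begin{equation}\label{step1}
\Theta\lesssim\Theta_0+\Theta_1,\qquad\Theta_1=\sup_{\tau,y}\int_{|v|\le2m}|h(\tau,y,v)|\,dv .
\end{equation}

To estimate $\Theta_1$, we integrate \eqref{duh} over $|v|\le2m$. The regions $\tau-\tau'\notin[\delta,1/\delta]$ and $|V(\tau')-w|\ge1/\delta$ contribute $O(\delta\Theta)$. In the remaining region, $|w|\le2m+1+1/\delta$ by Lemma \ref{char}, so that $|h|\le C_\delta|R|/\sqrt M$. Since $\mathsf k\in L^2$, the integral over $v$ and $w$ is at most
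$$C_\delta\Big(\int_{|v|\le2m}\int\frac{|R(\tau',Y(\tau'),w)|^2}{M(w)}\,dwdv\Big)^{1/2}.$$
We change variables from $v$ to $Y(\tau')$ by Lemma \ref{char}. The image has diameter $O(1/\delta)$, which is less than the period $1/\e$. Returning to the variable $x$, the last expression is at most $C_\delta\e^{-3/2}\sup\|R\|_2$. Therefore
$$\Theta_1\le C\Theta_0+C\delta\Theta+C_\delta\e^{-3/2}\sup\|R\|_2 .$$
We combine this with \eqref{Th0} and \eqref{step1}, and choose first $\delta$ and then $\e$ small.
\end{proof}

\section{Proof of the main result}\label{sproof}

We first record the local theory, in the variables \eqref{micro} and with $\nabla=\nabla_{y,v}$.

\begin{lemma}\label{local}
Let $\delta_*,\tau_*>0$ be sufficiently small, independently of $\e$. Suppose that $F(0)\ge0$, $\|F(0)-\bM\|_*\le\delta_*$ and $\|\nabla F(0)\|_*<\infty$. Then \eqref{vb} has a unique solution on $0\le\tau\le\tau_*$ in the class
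$$\sup_\tau\|F-\bM\|_*\le2\delta_*,\qquad\sup_\tau\|\nabla F\|_*<\infty,$$
and this solution is nonnegative.
\end{lemma}

\begin{proof}
Split $\cQ(F,G)=\cQ^+(F,G)-\nu[G]F$ into gain and loss terms. Starting from $F^0=F(0)$, solve
$$(\partial_\tau+v\cdot\nabla_y+\mathsf F_\pm[F^l]\cdot\nabla_v+\nu[F^l])F^{l+1}_\pm=\cQ^+(F^l,F^l)_\pm,\qquad F^{l+1}(0)=F(0).$$
The iterates are nonnegative. We have $|\mathsf F[F^l]|+|\nabla_y\mathsf F[F^l]|\lesssim\|F^l-\bM\|_*$. So as long as $\|F^l-\bM\|_*\le2\delta_*$, the damping coefficient in the equation for $F^{l+1}/M^{2/3}$ is at least $\nu/2$.

In Duhamel's formula, a source bounded by $\nu M^{2/3}$ then contributes $O(1)$, and a source bounded by $M^{2/3}$ contributes $O(\tau)$. By \eqref{Qinf}, collision terms with an argument $F^l-\bM$ or $F^{l+1}-\bM$ are of the first kind, with a factor $\delta_*$. By the proof of Lemma \ref{kernel}, the terms $\cQ^+(\bM,G)$, $\cQ^+(G,\bM)$ and $\nu[G]\bM$ are of the second kind. By translation invariance, $\nabla$ acts on the collision terms by the Leibniz rule. Taking suprema over $[0,\tau_*]$, we get
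\begin{align*}
\sup\|F^{l+1}-\bM\|_*&\le\delta_*+C(\tau_*+\delta_*)\delta_*,\\
\sup\|\nabla F^{l+1}\|_*&\le\|\nabla F(0)\|_*+C(\tau_*+\delta_*)\big(\sup\|\nabla F^l\|_*+\sup\|\nabla F^{l+1}\|_*\big).
\end{align*}
Thus the iterates stay in the stated class, with $\|\nabla F^l\|_*\le2\|\nabla F(0)\|_*$. In the same way, $\Delta_l(\tau)=\sup_{\tau'\le\tau}\|(F^{l+1}-F^l)(\tau')\|_*$ satisfies
$$\Delta_l(\tau)\le C\delta_*\Delta_{l-1}(\tau)+C\big(1+\|\nabla F(0)\|_*\big)\int_0^\tau\Delta_{l-1}\,d\tau' .$$
This is a contraction in the norm $\sup_\tau e^{-\Lambda\tau}\Delta_l(\tau)$ for large $\Lambda$, which gives existence. The same estimate gives uniqueness.
\end{proof}

Solutions in this class are Lipschitz in all variables, with derivatives bounded by $C_\e\nu M^{2/3}$. This justifies the computations of Sections \ref{sL2} and \ref{sLinf}, as well as the conservation of total momentum.

\begin{proof}[Proof of Theorem \ref{main}]
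We first show that $F^{\rm in}_\pm=\max\{F^a_\pm(0),0\}$ satisfies \eqref{data}. Fix a small $\alpha>0$. By Proposition \ref{coeff}, $|H(0)|\le C_\alpha M^{1-\alpha}$. Also $\mathcal M\gtrsim M^{1+\alpha}$ for small $\e$. So $F^a_\pm(0)$ can be negative only where $M^{2\alpha}\le C_\alpha\e^4$. There
$$|F^a_\pm(0)|\le C_\alpha M^{\frac13-\alpha}M^{\frac23}\le\e^kM^{\frac23},$$
provided $\alpha$ is small in terms of $k$ and $\e$ is small. The gradient bound in \eqref{data} is inherited from $F^a(0)$.

Now take any data satisfying \eqref{data}. Suppose that the solution exists and satisfies \eqref{boot} on $[0,t_0]$, where $0\le t_0\le c_0|\ln\e|$. The total momentum of $F$ is conserved, so Proposition \ref{coeff}(ii) gives
$$|\overline j|\lesssim\e^ke^{Ct},\qquad\|\cN\|_*\lesssim\e^{k+3}e^{Ct}.$$
By Proposition \ref{L2} and Gr\"onwall's inequality, $\cE(t)\lesssim\e^{2k-2}e^{Ct}$. Hence $\|R(t)\|_2\lesssim\e^{k-2}e^{Ct}$, and Proposition \ref{Linf} gives
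$$\|R(t)\|_*\le C\e^{k-\frac72}e^{Ct}\qquad(0\le t\le t_0).$$
The constant $C$ does not change when $c_0$ is decreased. We choose $c_0$ with $Cc_0\le\frac12$. Since $k\ge9$, it follows that $\|R(t_0)\|_*\le C\e^5$.

By Lemma \ref{local}, the solution extends for a further microscopic time $\tau_*$. On the part of this extension with $t\le c_0|\ln\e|$, equation \eqref{heq} still holds with $\tilde\nu_\pm\ge\nu/2$. Its right side is bounded by $C\nu(\delta_*\|R\|_*+\e\|\cN\|_*)+C\|R\|_*$. Thus, with suprema over that interval,
$$\sup\|R\|_*\le\|R(t_0)\|_*+C(\delta_*+\tau_*)\sup\|R\|_*+C\e\sup\|\cN\|_* .$$
For $\delta_*$ and $\tau_*$ fixed small enough, this gives $\sup\|R\|_*\lesssim\e^5$. So \eqref{boot} persists. Starting from $t_0=0$, we reach $t=c_0|\ln\e|$ in finitely many steps. This proves \eqref{est1}.

Finally, with $\phi,r,u$ the components of $Z^a$,
$$\int(F^a_+-F^a_-)\,dv=2\e\phi,\qquad\int v(F^a_++F^a_-)\,dv=2\e^3(1+\e^2r)u .$$
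Since $\phi_1=u_1=0$ and $k-\frac72-3\ge2$, estimate \eqref{est2} follows from \eqref{est1}, after increasing $C$ and decreasing $c_0$.
\end{proof}

\section{Appendix}

\subsection{Appendix 1: Estimates of kernels}
The two lemmas below are versions of classical estimates of Grad and Caflisch, see \cite{Ca}. We include proofs for the two-species operator.

\begin{lemma}\label{kernel}
We have $\bL=\nu-\mathcal K$, where $\mathcal K$ is an integral operator in $v$. For $0<\beta<1$ its kernel satisfies
$$|\mathcal K(v,w)|\frac{M^\beta(w)}{M^\beta(v)}\le\mathsf k_\beta(v-w),\qquad\mathsf k_\beta(z)=C_\beta|z|^{-1}e^{-c_\beta|z|^2}.$$
\end{lemma}

\begin{proof}
The operator $\mathcal K$ is a combination of the gain terms $Q^+(f,M)$ and $Q^+(M,f)$ and of the term $M\int|v-w|f(w)dw$. The bound is clear for the last one.

The two gain terms are equal. Indeed, write $v'=\frac12(v+v_*)+\frac12|v-v_*|\varsigma$ with $\varsigma\in\mathbb S^2$. Then $|(v-v_*)\cdot\omega|d\omega$ becomes a multiple of $|v-v_*|d\varsigma$, and $\varsigma\mapsto-\varsigma$ exchanges $v'$ and $v'_*$.

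To compute the gain term, write $v_*=v-\ell\omega+z$ with $z\perp\omega$. Then $v'=v-\ell\omega$ and $v'_*=v+z$. Integrating in $z$ and setting $w=v'$ gives
$$Q^+(f,M)(v)=C\int|v-w|^{-1}e^{-(v\cdot\omega)^2/2}f(w)\,dw,\qquad\omega=\frac{v-w}{|v-w|}.$$
We have $|v|^2-|w|^2=(v\cdot\omega)^2-(w\cdot\omega)^2$. So after multiplication by $M^\beta(w)/M^\beta(v)$, the exponent becomes
$$-\frac{1-\beta}2(v\cdot\omega)^2-\frac\beta2(w\cdot\omega)^2\le-\frac{\min\{\beta,1-\beta\}}4|v-w|^2. \qedhere$$
\end{proof}

Let $\mathcal G_l$ be the space of pairs whose derivatives in $v$ of order at most $l$ are $O(M^\beta)$ for every $\beta<1$, and let $\mathcal G=\bigcap_l\mathcal G_l$. These spaces are stable under $\cQ$ and under multiplication by polynomials.

\begin{lemma}\label{inverse}
For every microscopic $S\in\mathcal G$ there is a unique microscopic $H\in\mathcal G$ with $\bL H=S$.
\end{lemma}

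\begin{proof}
By \eqref{gap} there is a unique microscopic solution with $|H/M|_\nu<\infty$. We claim that every $H$ with $|H/M|_\nu<\infty$ satisfies
\begin{equation}\label{pw}
\sup|H|M^{-\beta}\le C_\beta\big(|H/M|_0+\sup|\bL H|M^{-\beta}\big),\qquad\tfrac12\le\beta<1 .
\end{equation}
For $\beta=\frac12$ this follows from $\nu|H|\le|\mathcal KH|+|\bL H|$ and $\mathsf k_{1/2}\in L^2$. For $\beta>\frac12$, let $W_n=M^{-1/2}\min\{M^{1/2-\beta},n\}$. Then
$$|\mathcal K(v,w)|\frac{W_n(v)}{W_n(w)}\le(\mathsf k_{1/2}+\mathsf k_\beta)(v-w).$$
Hence, for $|v|\ge m$,
$$W_n|H|\lesssim m^{-1}\sup W_n|H|+\sup|\bL H|M^{-\beta}.$$
We fix $m$ large, use the case $\beta=\frac12$ for $|v|\le m$, and let $n\to\infty$. This proves \eqref{pw}, so $H\in\mathcal G_0$.

Next let $H\in\mathcal G_0$ be any pair with $S=\bL H\in\mathcal G_1$. For $0<|z|\le1$ put $\delta_zH=(H(\cdot+z)-H)/|z|$. By translation invariance,
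$$\bL\delta_zH=\delta_zS+\cB(\delta_z\bM,H(\cdot+z)).$$
The right side is bounded in $\mathcal G_0$ uniformly in $z$. The moments of $\delta_zH$ against $1,v,|v|^2$ are also uniformly bounded. By \eqref{gap} and \eqref{pw}, $\delta_zH$ is bounded in $\mathcal G_0$. So $H\in\mathcal G_1$, and
$$\bL\partial_{v_i}H=\partial_{v_i}S+\cB(\partial_{v_i}\bM,H).$$
By induction on $l$, this identity shows that $H\in\mathcal G_0$ and $\bL H\in\mathcal G_l$ imply $H\in\mathcal G_l$.
\end{proof}

\subsection{Appendix 2: Global solutions of the limit system}
\begin{proposition}\label{limitsys}
For every $\phi^{\rm in}\in C^\infty(\T^3)$, system \eqref{H} with $\overline p=0$ has a unique smooth solution on $[0,\infty)\times\T^3$. Each of its derivatives is bounded there.
\end{proposition}

\begin{proof}
Up to a gradient, $-\phi\nabla\mu$ equals $-\kappa\dv(\nabla\phi\otimes\nabla\phi)$. Hence $u$ is determined by $\phi$, and
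$$\|u\|_{H^l}\lesssim\|\nabla\phi\|_{L^\infty}\|\phi\|_{H^l},\qquad l\ge1 .$$
So \eqref{H} has the form $\partial_t\phi+D\kappa\Delta^2\phi=\Psi(\phi)$, where $\Psi:H^m\to H^{m-2}$ is Lipschitz on bounded sets for $m\ge3$. It is therefore locally well posed in $H^m$, and it suffices to bound each $H^m$ norm uniformly in time.

The energy identity
$$\frac d{dt}\Big[\int\Big(\frac\kappa2|\nabla\phi|^2+\frac{\phi^4}{48}+\frac{\theta_*}2\phi^2\Big)dx+\frac7{48}\big(\overline{\phi^2}\big)^2\Big]=-D\|\nabla\mu\|^2-\eta\|\nabla u\|^2$$
gives $\|\phi\|_{H^1}\lesssim1$. Let $\Xi=(1+\|\phi\|_{H^{m+2}})^{1/(m+1)}$. By interpolation and Agmon's inequality, for $1\le l\le m+2$,
\begin{gather*}
\|\phi\|_{H^l}\lesssim\Xi^{l-1},\qquad\|\phi\|_{L^\infty}\lesssim\Xi^{1/2},\qquad\|\nabla\phi\|_{L^\infty}\lesssim\Xi^{3/2},\\
\|u\|_{H^l}\lesssim\Xi^{l+1/2},\qquad\|u\|_{L^\infty}\lesssim\Xi^2 .
\end{gather*}
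The product estimate then yields
$$\|\Psi(\phi)\|_{H^{m-2}}\lesssim\|\phi\|_{H^m}+\|\phi^3\|_{H^m}+\|u\phi\|_{H^{m-1}}\lesssim\Xi^m .$$
So $\frac d{dt}\|\phi\|_{H^m}^2+c\,\Xi^{2m+2}\lesssim1+\Xi^{2m+1}$, and therefore $\frac d{dt}\|\phi\|_{H^m}^2+c'\|\phi\|_{H^m}^2\lesssim1$. Time derivatives are bounded by means of the equation.
\end{proof}

\subsection{Appendix 3: Construction and estimates of coefficients}
\begin{proposition}\label{coeff}
\emph{(i)} System \eqref{S1}, \eqref{S2}, \eqref{S3} has a unique formal solution $Z=\sum\e^nZ_n$ with $\phi|_{t=0}=\phi^{\rm in}$. The $Z_n$ are smooth, and $H_n$ is a finite sum of products of functions of $(t,x)$ with elements of $\mathcal G$. Each $(t,x)$ derivative of $Z_0$ is bounded. Each $(t,x)$ derivative of $Z_n$ is $O(e^{Ct})$, where $C$ depends on $n$ and on the derivative. Moreover, $\phi_1=u_1=0$.

\emph{(ii)} Let $c_0$ and $\e$ be small and $t\le c_0|\ln\e|$. Then $Z^a$ and its $(t,x)$ derivatives of order at most two are uniformly bounded. For $H$ this is meant in the norm $\|H\|_*+\|\nabla_vH\|_*$. Furthermore,
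$$|\nabla\ln\rho_\pm-E^a_\pm|\lesssim\e^3,\qquad\|\cN(F^a)\|_*+\Big|\sum_\pm\iint vF^a_\pm\Big|\lesssim\e^{k+3}e^{Ct}.$$
\end{proposition}

\begin{proof}
(i) The coefficient $Z_0$ is given by Proposition \ref{limitsys}, together with \eqref{S1}, \eqref{S2} and $\vartheta_0=0$. Let $n\ge1$, and suppose that $Z_0,\dots,Z_{n-1}$ have the stated properties. We use dots for terms determined by these coefficients. Such terms are smooth, and each of their derivatives grows at most exponentially. At order $\e^n$, the equations \eqref{S1} and \eqref{S3} read
\begin{gather*}
r_n=\tfrac12(\phi_0\phi_n)^\circ+\cdots,\qquad\theta_n=\tfrac23\overline{\phi_0\phi_n}+\cdots,\qquad\lambda\Delta\vartheta_n=\cdots,\\
\mu_n=-\kappa\Delta\phi_n+(\phi_0^2+\theta_0-r_0)\phi_n+(\theta_n-r_n)\phi_0+\cdots,\\
-\eta\dv\sigma(u_n)+\nabla p_n+(\phi_0\nabla\mu_n+\phi_n\nabla\mu_0)^\circ=\cdots,\qquad\dv u_n=\cdots,\qquad\overline{u_n}=\cdots,\\
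\partial_t\phi_n+\dv(\phi_0u_n+\phi_nu_0)=D\Delta\mu_n+\cdots .
\end{gather*}
The sources in the Poisson, Stokes and divergence equations have mean zero. So $\vartheta_n$ is determined, and $r_n,\theta_n,\mu_n,u_n,p_n$ are affine functions of $\phi_n$. The linear part of $\phi_n\mapsto\mu_n$ has order two, and that of $\phi_n\mapsto u_n$ has order one. The last equation becomes
$$\partial_t\phi_n+D\kappa\Delta^2\phi_n=\mathcal A(t)\phi_n+\cdots,\qquad\phi_n(0)=0 .$$
Here $\mathcal A(t):H^{m+2}\to H^m$ is bounded uniformly in $t$ for each $m$, and so are its time derivatives. This linear parabolic problem has a unique smooth solution. The $H^m$ energy estimates give exponential bounds for its space derivatives, and the equation gives them for its time derivatives. Finally, $H_n$ is given by \eqref{S2}, and it has the stated form by Lemma \ref{inverse}.

The substitution $\e\mapsto-\e$, $F_\pm(v)\mapsto F_\mp(-v)$ changes $\cN$ only by a sign and the same exchange. It preserves \eqref{ansatz} and \eqref{con}, and it replaces $(\phi,u)(\e)$ by $(\phi,u)(-\e)$. By uniqueness, $\phi$ and $u$ are even series in $\e$. Hence $\phi_1=u_1=0$.

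(ii) Only finitely many derivatives of $Z_1,\dots,Z_{k+2}$ are involved, and they are all $O(e^{C_1t})$ for some $C_1$. If $c_0C_1\le\frac12$, they are $O(\e^{-1/2})$. This gives the uniform bounds on $Z^a$.

For fixed $t$, regard $\e\cN(F^a)$ as a function of the parameter on $[0,\e]$. On this interval $\rho_\pm$ and $T$ stay close to one. So the function is smooth with values in the norm $\|\cdot\|_*$, and its derivative of order $k+4$ is bounded by $Ce^{Ct}$. Now $F^a$ agrees with the formal solution through order $\e^{k+3}$. Hence the Taylor coefficients of $\e\cN(F^a)$ vanish through that order, and $\|\cN(F^a)\|_*\lesssim\e^{k+3}e^{Ct}$.

The same argument shows that \eqref{gradm} and the vanishing of the total momentum hold for $Z^a$ up to $O(\e^{k+3}e^{Ct})$. After decreasing $c_0$, this error is $O(\e^3)$. Since also $(\overline T-1)\nabla\ln\rho_\pm=O(\e^3)$, the bound on $\nabla\ln\rho_\pm-E^a_\pm$ follows.
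\end{proof}

\end{document}
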